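\documentclass[10pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{example}[definition]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\fr}{\mathfrak}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\Cur}{\operatorname{Cur}}
\newcommand{\Vir}{\operatorname{Vir}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ep}{\varepsilon}
\newcommand{\lact}{\triangleright}
\newcommand{\ract}{\triangleleft}

\title{Vertex Bialgebras and the Quantization of Finite Lie Conformal Bialgebras}
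\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every Lie conformal bialgebra which is free of finite rank is shown to be the classical limit of a vertex bialgebra. This is a vertex-algebraic counterpart of the existence theorem of Etingof and Kazhdan. The underlying Lie conformal algebra may contain Virasoro algebras and may have any radical. It follows that all formal coisson-Lie groups of finite type can be quantized, although general Poisson vertex algebras cannot. For the proof, a dual Yangian with a unitary $R$-matrix is attached to every finite quadratic Lie conformal algebra, and every Lagrangian subalgebra is quantized to a coideal subalgebra on which the $R$-matrix is trivial.
\end{abstract}

\tableofcontents

\section{Introduction}
The chiral de Rham complex of Malikov-Schechtman-Vaintrob \cite{MSV99} and the chiral equivariant cohomology of Lian-Linshaw \cite{LL07} replace classical objects of differential geometry by vertex algebras. Okumura \cite{Oku13} carried this program over to Lie algebroids and Poisson manifolds, with Poisson-Lie groups as his final examples. His Lie algebroid complexes are commutative as vertex superalgebras. Their part of degree zero consists of the functions on a jet space, and a Poisson structure makes this part a \textit{Poisson vertex algebra}, also called a \textit{coisson algebra}. The problem of deforming coisson algebras into noncommutative vertex algebras was posed by Beilinson-Drinfeld \cite{BD04}. Its obstruction theory was developed by Butson-Nair \cite{BN26}; the relevant cohomology was related to Lie algebroids by Bouaziz \cite{Bou20}. Tamarkin \cite{Tam02} proposed a chiral version of Kontsevich's formality theorem, but it was recently shown in \cite{FCF26} that chiral formality fails and that obstructions do occur.

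For groups, the classical quantization problem was solved by Etingof-Kazhdan \cite{EK96}, who quantized all Lie bialgebras. In the theory of vertex algebras, Lie bialgebras are replaced by the \textit{Lie conformal bialgebras} of Liberati \cite{Lib08}, and quantum groups by the \textit{vertex bialgebras} of Li \cite{Li07}. The corresponding notion of quantization is formulated by Fang-Ikeda \cite{FI26}. Several constructions are known. Linshaw-Malikov \cite{LM19} quantized the Khesin-Zakharevich group, a coisson-Lie group of infinite type, and observed that jet groups of Poisson-Lie groups are coisson-Lie groups. Zeng \cite{Zen26} obtained coproducts on vertex algebras from matched pairs of Lie algebras. Meromorphic coproducts, which are dual to vertex operators, were studied for Yangians of semisimple and cotangent Lie algebras in \cite{GTW21,AN24} and for cohomological Hall algebras in \cite{JKL26}. We know of no general existence theorem in the literature.

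In this paper, we solve the existence problem in finite rank.

\begin{maintheorem}
Every Lie conformal bialgebra which is free of finite rank over $\C[T]$ has a quantization.
\end{maintheorem}

Quantizations are defined in Definition \ref{df: quantization}, and the theorem is proved as Theorem \ref{thm: main}. The jet groups of Poisson-Lie groups correspond to the special case where the bracket and the cobracket contain no derivatives. In general both are bidifferential operators of arbitrary order, and the group may contain formal diffeomorphisms of the disc.

The proof has three steps. First, we attach to the double $D$ of the bialgebra a dual Yangian $F$ with a unitary $R$-matrix. For this we split $D$ into a semisimple current algebra and an algebra with a three-step filtration. The first summand is treated by Drinfeld's Yangian. On functions of small weight for the second, the exponential of the classical $r$-matrix already solves the quantum Yang-Baxter equation, and these functions generate a flat deformation. Secondly, we quantize each Lagrangian subalgebra of $D$ to a coideal subalgebra of $F$ on which the $R$-matrix is trivial. Thirdly, two complementary Lagrangian subalgebras give a twist which turns the exchange relations of $F$ into the locality axiom.

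Several ideas come from earlier work. The twist imitates the one in \cite{EK96} (see also \cite{Sev16}), with a spectral $R$-matrix in place of the associator. Twists which factorize spectral $R$-matrices appear in \cite{GTW21,AN24}, and dual Yangians are treated in \cite{EK98,Wen22}. We use the construction of \cite{FRT90}; exponentials of nilpotent classical $r$-matrices were considered in \cite{GGS93}. Our structure theory is modelled on that of quadratic Lie algebras \cite{MR85} and of their Lagrangian subalgebras in the reductive case \cite{Del01}.

Section 2 fixes the definitions and lists the results that we quote. Section 3 describes quadratic Lie conformal algebras and their Lagrangian subalgebras. The three steps above occupy Sections 4, 5 and 6. At the end of Section 6 we apply the result to coisson-Lie groups and return to Poisson-Lie groups.

\vspace{10pt}
The ground field is $\C$. A $\C[T]$-module is called \textit{finite} if it is free of finite rank. We make no claim about bialgebras of infinite rank or with torsion, nor about uniqueness or functoriality of quantizations.

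\section{Preliminaries}
\subsection{Lie Conformal Bialgebras}
Our references for vertex algebras and Lie conformal algebras are \cite{FBZ04,Kac98}. We write $T$ for the translation operator and $[a_\lambda b]=\sum_{n\ge0}a_{(n)}b\,\lambda^n/n!$. Torsion elements of a Lie conformal algebra are central. The current algebra $\Cur\fr k=\fr k[T]$ has the bracket $[a_\lambda b]=[a(-\lambda),b(\lambda+T)]$, and $\Vir=\C[T]v$ has the bracket $[v_\lambda v]=(T+2\lambda)v$. \textit{Semisimple} means that there is no nonzero abelian ideal.

\begin{theorem}[D'Andrea-Kac \cite{DK98}]\label{thm: DK}
A Lie conformal algebra which is finitely generated over $\C[T]$ has a largest solvable ideal, the radical, and the quotient is semisimple. If it is semisimple, then it is a direct sum of the simple algebras $\Vir$ and $\Cur\fr k$ with $\fr k$ simple, and of the standard semidirect products $\Vir\ltimes\Cur\fr k$ with $\fr k$ semisimple.
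\end{theorem}

A \textit{Lie conformal bialgebra} is a Lie conformal algebra $L$ with a Lie cobracket $\delta:L\to L\otimes L$ which commutes with $T$ and satisfies $\delta([a_\lambda b])=a_\lambda\delta(b)-b_{-\lambda-T}\delta(a)$. A \textit{vertex bialgebra} is a vertex algebra with a coalgebra structure whose coproduct $\Delta$ and counit $\ep$ are vertex algebra morphisms. The universal enveloping vertex algebra $V(L)$ is a vertex bialgebra in which $L$ is primitive.

\begin{definition}\label{df: quantization}
A \textbf{quantization} of $(L,\delta)$ is a topologically free $\C[[\hbar]]$-module $\mathcal V$ with compatible structures of vertex bialgebras over $\C[\hbar]/\hbar^N$ on all $\mathcal V/\hbar^N\mathcal V$, together with an isomorphism of vertex bialgebras $\mathcal V/\hbar\mathcal V\cong V(L)$, such that
$$
(\Delta-\Delta^{\op})\hat a\equiv\hbar\,\delta(a)\mod\hbar^2
$$
whenever $\hat a\in\mathcal V$ lifts $a\in L$.
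\end{definition}

Let $D$ be a finite Lie conformal algebra. An \textit{invariant form} on $D$ is a bilinear map $\langle\,\cdot\,{}_\lambda\,\cdot\,\rangle$ to $\C[\lambda]$ such that
$$
\langle Ta_\lambda b\rangle=-\lambda\langle a_\lambda b\rangle,\quad
\langle a_\lambda b\rangle=\langle b_{-\lambda}a\rangle,\quad
\langle[a_\lambda b]_{\lambda+\mu}c\rangle=\langle a_\lambda[b_\mu c]\rangle.
$$
We call $D$ \textit{quadratic} if it is given an invariant form whose Gram matrix is invertible over $\C[\lambda]$. Then $N^{\perp\perp}$ is the saturation of a submodule $N$. A subalgebra $L$ is \textit{Lagrangian} if $L=L^\perp$.

Let $D$ be quadratic. The quotient of $D\otimes\C((t))$ by the image of $T\otimes1+1\otimes\partial_t$ is a Lie algebra with a symmetric invariant form:
$$
[a\otimes f,b\otimes g]=\sum_{n\ge0}a_{(n)}b\otimes\frac{f^{(n)}g}{n!},\qquad
(a\otimes f,b\otimes g)=\operatorname{Res}_t\bigl(\langle a_{\partial_t}b\rangle f\bigr)g.
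$$
The image $\fr d$ of $D\otimes\C[[t]]$ is the \textit{annihilation algebra}. It is isotropic, it is linearly compact, and it has the derivation $\partial=1\otimes\partial_t$. The pairing $a(x)=(a\otimes t^{-1},x)$ identifies $D$ with the continuous dual of $\fr d$, and $T$ with the transpose of $\partial$. If $L\subset D$ is a saturated subalgebra, its annihilation algebra $\fr l\subset\fr d$ has annihilator $L^\perp$.

\begin{theorem}[Liberati \cite{Lib08}]\label{thm: double}
For a finite Lie conformal bialgebra $(L,\delta)$, there is a quadratic Lie conformal algebra $D=L_+\oplus L_-$, the double, in which $L_\pm$ are Lagrangian subalgebras, $L_-=L$, and the bracket of $\fr l_+$ is the transpose of $\delta$.
\end{theorem}

The \textit{classical $r$-matrix} of $D$ is the bilinear form
\begin{equation}\label{eq: r}
r(z)(a,b)=\langle a_{-\partial_z}b\rangle z^{-1}=a\bigl(b\otimes(z+t)^{-1}\bigr)=b\bigl(a\otimes(z-t)^{-1}\bigr).
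\end{equation}
It satisfies $r(z)(Ta,b)=\partial_zr(z)(a,b)=-r(z)(a,Tb)$ and $r_{21}(-z)=-r(z)$. With $r_{ij}=r_{ij}(z_i-z_j)$, we also have
\begin{equation}\label{eq: CYBE}
[r_{12},r_{13}]+[r_{12},r_{23}]+[r_{13},r_{23}]=0.
\end{equation}
Indeed, the values of the three terms on $a_1\otimes a_2\otimes a_3$ are the residues at $t=z_1,z_2,z_3$ of the rational function which defines $(A_1,[A_2,A_3])$ for $A_i=a_i\otimes(t-z_i)^{-1}$. For the current algebra of a quadratic Lie algebra with Casimir tensor $\Omega$, we have $r(z)=\Omega/(z+t_1-t_2)$.

\subsection{Formal Groups and Complete Vertex Algebras}
If $N$ is the continuous dual of a linearly compact Lie algebra $\fr n$, we set
$$
\cO(N):=\prod_{k\ge0}S^k(N),
$$
with the product of the discrete topologies. The Campbell-Hausdorff formula makes it the Hopf algebra of functions on the formal group $\exp\fr n$. The elements of $U(\fr n)$ are continuous functionals on $\cO(N)$ and separate its points. We write $df\in N$ for the linear term of $f\in\cO(N)$.

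All topological modules below are complete and have a countable basis of open submodules. Maps are continuous and tensor products are completed. They are taken over $\C[[\hbar]]$ when this makes sense. We set $F((z)):=\varprojlim(F/O)((z))$, where $O$ runs over the open submodules, and use the same convention for other rings of functions.

A \textit{form} on a coalgebra over $\C[[\hbar]]$ is a linear map to $\Bbbk[[\hbar]]$, where $\Bbbk$ is a ring of functions in the variables $z,w,\dots$. Forms are multiplied by convolution. They act on the left and on the right by
$$
\phi\lact x=x_{(1)}\phi(x_{(2)}),\qquad x\ract\phi=\phi(x_{(1)})x_{(2)}.
$$
If a form $\phi\equiv1\bmod\hbar$ vanishes on a closed coideal, then so does $\phi^{-1}=\sum_k(1-\phi)^k$.

A \textit{complete vertex algebra} is an inverse limit of vertex algebras.

\begin{lemma}\label{lem: complete VA}
Let $F$ have an operator $T$ and a basis of open $T$-stable submodules. Let $Y:F\otimes F\to F((z))$ satisfy the vacuum and translation axioms. Suppose that, modulo each such submodule $O$, the series $Y(f,z)Y(g,w)h$ and $Y(g,w)Y(f,z)h$ are expansions of one element of $(F/O)[[z,w]][z^{-1},w^{-1},(z-w)^{-1}]$. Then $F$ is a complete vertex algebra.
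\end{lemma}
\begin{proof}
The proofs of skew-symmetry and associativity in \cite[Section 3.2]{FBZ04} involve only three elements at a time, and apply modulo $O$. Thus $Y(Y(f,z-w)g,w)h$ is an expansion of the same element. Let $N$ consist of all $h$ with $Y(F,z)h\subset O((z))$. It is open by continuity, $T$-stable, and contained in $O$. It is stable under all $g_{(n)}$ by associativity, and hence an ideal by skew-symmetry. In $F/N$ the agreement of the three expansions gives the Borcherds identity.
\end{proof}

\subsection{Yangians of Semisimple Lie Algebras}\label{subsection: Yangians}
Let $\fr s$ be a semisimple Lie algebra with a nondegenerate invariant form. We use the following facts on its Yangian $\sY=\sY(\fr s)$. An arbitrary form is reduced to the usual one by rescaling $\hbar$ on each simple ideal.

\medskip\noindent\textbf{(D1)} (\cite{Dri85,GRW19}) $\sY$ is an $\mathbb N$-graded Hopf algebra, free over $\C[\hbar]$, with $\sY/\hbar\sY=U(\fr s[t])$ and $\deg\hbar=\deg t=1$. It has a derivation and coderivation $\partial$ of degree $-1$ which lifts $\partial_t$. It is functorial for isometries and takes orthogonal sums to tensor products. Changing the sign of the form preserves the algebra and $\partial$, and replaces $\Delta$ by $\Delta^{\op}$. This is visible in Drinfeld's first presentation.

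\medskip\noindent\textbf{(D2)} (\cite[Theorem 3]{Dri85}, \cite{GTW21,Wen22}) Set $\Delta_z=(e^{z\partial}\otimes1)\Delta$ and $\Delta_z^{\op}=(e^{z\partial}\otimes1)\Delta^{\op}$. There is a unique $\sR(z)\in1+z^{-1}\sY^{\otimes2}[[z^{-1}]]$ such that
$$
\sR\,\Delta_z(y)=\Delta_z^{\op}(y)\,\sR,\qquad
(\Delta\otimes1)\sR=\sR_{13}\sR_{23},\qquad
(1\otimes\Delta)\sR=\sR_{13}\sR_{12}.
$$
It has degree $0$ if $\deg z=1$. It satisfies $\sR_{21}(-z)\sR(z)=1$, $(\partial\otimes1)\sR=\partial_z\sR=-(1\otimes\partial)\sR$ and $\sR\equiv1+\hbar r(z)\bmod\hbar^2$.

\medskip\noindent\textbf{(D3)} (\cite{Dri88,GT13,GTW21}) For any choice of simple roots $\alpha_i$, the algebra $\sY$ has Drinfeld's second presentation, with generators $x^\pm_{i,k}$ and commuting generators $\xi_{i,k}$. The generators indexed by a subdiagram satisfy the relations of the Yangian of that subdiagram. Define $t_{i,k}$ by $\hbar\sum_kt_{i,k}u^{-k-1}=\log(1+\hbar\sum_k\xi_{i,k}u^{-k-1})$, and set $\theta_i(v)=\sum_kt_{i,k}v^k/k!$. Then $\partial x^\pm_{i,k}=kx^\pm_{i,k-1}$, $\partial\theta_i(v)=v\theta_i(v)$, and
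\begin{gather}
\label{eq: theta}
[\theta_i(v),x^\pm_{j,l}]=\pm b_{ij}(\hbar v)\sum_k\frac{v^k}{k!}x^\pm_{j,l+k},\qquad b_{ij}(x)=\frac{2\sinh((\alpha_i,\alpha_j)x/2)}{x},\\
\label{eq: coproduct t}
\Delta(t_{i,1})=t_{i,1}\otimes1+1\otimes t_{i,1}-\hbar\sum_{\beta>0}(\beta,\alpha_i)\,x^-_\beta\otimes x^+_\beta.
\end{gather}
Here $x_\beta^\pm\in\fr s$ are dual root vectors. The primitive subspace $\fr s$ and the $t_{i,1}$ generate $\sY$.

\medskip
We will often check statements about graded $\C[\hbar]$-modules modulo $\hbar$ and conclude by induction on the degree. For example, a free $\mathbb N$-graded bialgebra which is conilpotent modulo $\hbar$ is conilpotent: a high iterate of the reduced coproduct takes an element to $\hbar$ times a tensor of smaller degree.

\section{Quadratic Lie Conformal Algebras}
\subsection{Splitting off the Semisimple Part}

\begin{lemma}\label{lem: Cur}
Let $\fr k$ be a simple Lie algebra.
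\begin{enumerate}[$(1)$]
\item Every invariant form on $\Vir$ is zero. Every invariant form on $\Cur\fr k$ is given on $\fr k$ by a constant multiple of the Killing form.
\item Every central extension of $\Cur\fr k$ by a free module $I$ splits.
\item Let $Q\subset\Cur\fr s$ be a subalgebra, with $\dim\fr s<\infty$, and let $\fr q\subset\fr s$ be the span of the coefficients of its elements. Then $\fr q$ is a subalgebra. If $\fr q$ is semisimple, then $Q=\Cur\fr q$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For $p(\lambda)=\langle v_\lambda v\rangle$, invariance reads $(\lambda-\mu)p(\lambda+\mu)=(\lambda+2\mu)p(\lambda)$; set $\mu=\lambda$. For $a,b,c\in\fr k$, invariance shows that $\langle[a,b]_{\lambda+\mu}c\rangle$ does not depend on $\mu$.

(2) The operators $a_{(0)}$ define an action of $\fr k$ on the extension, which is trivial on $I$. By Whitehead's lemma, $\fr k\subset\Cur\fr k$ has an equivariant lift. For this lift $[a_\lambda b]=[a,b]+(a,b)\phi(\lambda)$ with $\phi\in I[\lambda]$. The Jacobi identity says that $\phi$ is additive, so that $\phi=\lambda u$. Skew-symmetry gives $Tu=0$, and hence $u=0$.

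(3) The span of the coefficients of $[Q_1,Q_2]$ is $[\fr q_1,\fr q_2]$. So $\fr q$ is a subalgebra, and abelian ideals of $Q$ give abelian ideals of $\fr q$. If $\fr q$ is semisimple, then so is $Q$. A Virasoro element $v\in\fr s[T]$ would satisfy $[v(0),v(T)]=Tv(T)$, which is impossible by degree. By Theorem \ref{thm: DK}, there is an isomorphism $\Cur\fr h\to Q$ with $\fr h$ semisimple. Write it as $a\mapsto\sum_n\phi_n(a)(-T)^n/n!$ on $\fr h$. Then $at^n\mapsto\phi_n(a)$ is a surjective Lie algebra morphism $\fr h[t]/t^N\to\fr q$ for large $N$. It kills the nilpotent ideal generated by $t\fr h$. Thus $\phi_n=0$ for $n>0$.
\end{proof}

\begin{definition}
A quadratic Lie conformal algebra is of \textbf{nil type} if it has a saturated ideal $I$ such that $I\subset I^\perp$ and $[I^\perp,I^\perp]\subset I$.
\end{definition}

For every ideal $I$, invariance implies that $I^\perp$ is an ideal and that $[I,I^\perp]=0$. No condition is imposed on the quotient by $I^\perp$.

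\begin{proposition}\label{prop: decomposition}
Every quadratic Lie conformal algebra is an orthogonal sum of ideals $D=\Cur\fr s\oplus D'$, where $\fr s$ is a semisimple quadratic Lie algebra and $D'$ is of nil type.
\end{proposition}
\begin{proof}
Let $I$ be a maximal isotropic ideal. It is saturated, since the torsion of $\bar D=D/I$ is central. Set $W=I^\perp/I$ and $W_1=[W,W]$. If $W_1=0$, then $D$ is of nil type. Assume $W_1\ne0$.

By maximality, $N\cap N^\perp=0$ for every ideal $N$ of $\bar D$ contained in $W$. If $N$ is abelian, then $[N,W]\subset N\cap N^\perp=0$, and so $N$ is orthogonal to $W_1$. Hence $W_1$ contains no nonzero abelian ideal of $\bar D$. It therefore meets the radical of $\bar D$ trivially, and embeds as an ideal in the semisimple quotient. By Theorem \ref{thm: DK}, the sum of the simple ideals of this quotient has zero centralizer. So $W_1$ contains an ideal $N$ of $\bar D$ isomorphic to $\Vir$ or to $\Cur\fr k$ with $\fr k$ simple.

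The form on $N$ is nonzero, so $N\cong\Cur\fr k$ by Lemma \ref{lem: Cur}(1). By Lemma \ref{lem: Cur}(2), the preimage of $N$ in $D$ is $\Cur\fr k\oplus I$. Its derived algebra $\Cur\fr k$ is an ideal of $D$ whose Gram matrix is constant and invertible. It is thus an orthogonal direct summand, and we conclude by induction on the rank.
\end{proof}

\subsection{Lagrangian Subalgebras}
For a quadratic Lie algebra $\fr k$, let $\bar{\fr k}$ be the same algebra with the opposite form.

\begin{proposition}\label{prop: Lagrangian}
Let $L\subset D=\Cur\fr s\oplus D'$ be a Lagrangian subalgebra. There is a parabolic subalgebra $\fr m\oplus\fr a\oplus\fr n$ of $\fr s$, with nilradical $\fr n$ and with a Levi factor having semisimple part $\fr m$ and center $\fr a$, such that
$$
L=\Cur\fr n\oplus\Cur\fr q\oplus L'.
$$
Here $\fr q$ is the diagonal for an isometric isomorphism $\fr m\cong\fr k\oplus\bar{\fr k}$, and $L'$ is a Lagrangian subalgebra of the algebra $D''=\Cur\fr a\oplus D'$, which is of nil type.
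\end{proposition}
\begin{proof}
Choose a parabolic subalgebra $\fr p=\fr m\oplus\fr a\oplus\fr n$ minimal with $L\subset\Cur\fr p\oplus D'$. Taking orthogonal complements gives $\Cur\fr n\subset L$. Hence $L=\Cur\fr n\oplus L_0$, with $L_0$ Lagrangian in $\Cur\fr m\oplus D''$. The ideal $I$ of $D'$ also makes $D''$ of nil type; below $I^\perp$ is taken in $D''$.

Let $Q$ be the projection of $L_0$ to $\Cur\fr m$, and $\fr q$ the span of its coefficients. It lies in no proper parabolic subalgebra of $\fr m$. Its algebraic hull is therefore reductive by \cite{BT71}, and has no center because the centralizer of a torus is a Levi subalgebra. A Lie algebra has the same derived algebra as its hull, so $\fr q$ is semisimple. By Lemma \ref{lem: Cur}(3), $Q=\Cur\fr q$.

The intersection $L_0\cap\Cur\fr m=Q^\perp=\Cur\fr q^\perp$ is an ideal of $Q$. Let $P$ be the projection of $L_0\cap(\Cur\fr m\oplus I^\perp)$. It is an ideal of $Q$ containing $Q^\perp$, and $[P,[P,P]]\subset Q^\perp$. Since $Q/Q^\perp$ is semisimple, $P=Q^\perp$. So any $x\in Q$ is orthogonal to $L_0\cap(\Cur\fr m\oplus I^\perp)$, which is the orthogonal complement of $L_0+I$. Thus $p(T)x\in L_0+I$ for some $p\ne0$, and $p(T)x\in P$. As $P=Q^\perp$ is saturated, $Q=Q^\perp$. This gives $L_0=Q\oplus L'$, and $\fr q$ is Lagrangian in $\fr m$.

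As a $\fr q$-module, $\fr m\cong\fr q\oplus\fr q^*$. For a simple ideal $\fr q_i$ of $\fr q$, let $\fr m_i\cong\fr q_i^{\oplus2}$ be the isotypic component. It is the centralizer of the other $\fr q_j$, and $[\fr m_i,\fr m_j]=0$ for $i\ne j$ because $\fr q_i\otimes\fr q_j$ does not occur in $\fr m$. So $\fr m_i$ is an ideal. It is not simple, since its Killing form is nonzero on the isotropic subalgebra $\fr q_i$. Hence it has two simple ideals, and $\fr q_i$ projects isomorphically onto both. Isotropy says that the two induced forms on $\fr q_i$ are opposite.
\end{proof}

\section{Dual Yangians}
\subsection{Definition of Dual Yangians}
For an augmented algebra $F$ over $\C[[\hbar]]$, set $\fr i=\ker\ep+\hbar F$. We call $F$ \textit{adic} if the closures $F^k$ of the ideals $\fr i^k$ form a basis of open submodules. If $T$ is a derivation of $F$, set
$$
m_z(f\otimes g)=(e^{zT}f)g,\qquad m_z^{\op}(f\otimes g)=g(e^{zT}f).
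$$
When a map $F/\hbar F\to\cO(D)$, $f\mapsto\bar f$, is given, we write $df$ for $d\bar f$.

\begin{definition}\label{df: dual Yangian}
A \textbf{dual Yangian} of a quadratic Lie conformal algebra $D$ is an adic bialgebra $F$ with a derivation and coderivation $T$, a bialgebra morphism $F/\hbar F\to\cO(D)$ commuting with $T$, and a form $R(z):F\otimes F\to\C[z^{-1}][[\hbar]]$, such that:
\begin{enumerate}
\item[\upshape(Y0)] $f\mapsto\bar f$ lifts to an isomorphism of topological modules $F\cong\cO(D)[[\hbar]]$;
\item[\upshape(Y1)] $m_z(x\ract R)=m_z^{\op}(R\lact x)$ for $x\in F\otimes F$;
\item[\upshape(Y2)] $R(fg,h)=(R_{13}R_{23})(f\otimes g\otimes h)$, $R(f,gh)=(R_{13}R_{12})(f\otimes g\otimes h)$, and $R(1,f)=R(f,1)=\ep(f)$;
\item[\upshape(Y3)] $R(Tf,g)=\partial_zR(f,g)=-R(f,Tg)$;
\item[\upshape(Y4)] $R_{21}(-z)R(z)=1$;
\item[\upshape(Y5)] $R(f,g)\equiv\ep(f)\ep(g)+\hbar\,r(z)(df,dg)\bmod\hbar^2$.
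\end{enumerate}
\end{definition}

By (Y2) and (Y3), pairing (Y1) with a third element gives the quantum Yang-Baxter equation
\begin{equation}\label{eq: QYBE}
R_{12}R_{13}R_{23}=R_{23}R_{13}R_{12},\qquad R_{ij}=R_{ij}(z_i-z_j).
\end{equation}

Let $(f_i)$ be a totally ordered family in $\ker\ep$ such that the $df_i$ form a basis of a subspace $N\subset D$. Sending monomials in the $df_i$ to ordered monomials in the $f_i$ defines a map $\sigma:\bigl(\prod_kS^k(N)\bigr)[[\hbar]]\to F$. If $\sigma$ is a topological isomorphism onto a submodule, we say that the ordered monomials are a \textit{topological basis} of it. Under (Y0), they are a topological basis of $F$ whenever $N=D$. Indeed, $\sigma$ is then an isomorphism modulo $\hbar$ by the formal inverse function theorem.

\begin{lemma}\label{lem: flatness}
Let $F$ be an adic algebra with a morphism $F/\hbar F\to\cO(D)$ of augmented algebras. Let $f_i\in\ker\ep$ be such that the $df_i$ are a basis of $D$. Suppose that $\hbar$ and the $f_i$ span $F^1/F^2$, that $[f_i,f_j]\in\hbar\fr i$, and that $\bar f=0$ for every $\hbar$-torsion element $f$. Then {\upshape(Y0)} holds.
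\end{lemma}
\begin{proof}
By induction on $k$, the space $F^k/F^{k+1}$ is spanned by the products of $\hbar^j$ and ordered monomials of length $k-j$. So $\sigma$ is surjective and open. If $\sigma(\hbar^jp)=0$ with $p\not\equiv0\bmod\hbar$, then $\sigma(p)$ is a torsion element whose image in $\cO(D)$ is nonzero. Hence $\sigma$ is injective.
\end{proof}

\subsection{Nil Type Cases}
Let $D$ be of nil type and $\cO=\cO(D)$. Give the elements of $I$, $I^\perp$ and $D$ \textit{weight} at most $0$, $1$ and $2$, respectively. This extends multiplicatively to filtrations of the spaces $\cO^{\otimes n}$ by closed $T$-stable subspaces $(\cO^{\otimes n})_{\le k}$. The dual filtration $\fr d=\fr d^0\supset\fr d^1\supset\fr d^2\supset0$ consists of the annihilation algebras of $D$, $I^\perp$ and $I$. Since $[\fr d^i,\fr d^j]\subset\fr d^{i+j}$, the coproduct does not increase the total weight.

Regard $r(z)$ as a form on $\cO\otimes\cO$ by means of $d\otimes d$. It vanishes in weight at most $1$. Therefore
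\begin{equation}\label{eq: weight}
\text{a product of $k$ forms $r_{ij}$ vanishes on $(\cO^{\otimes n})_{\le2k-1}$.}
\end{equation}
Let $C=\cO_{\le2}$, a subcoalgebra, and $\rho(z)=\exp(\hbar r(z))$.

\begin{lemma}\label{lem: exp}
The form $\rho$ satisfies \eqref{eq: QYBE} on $C^{\otimes3}$.
\end{lemma}
\begin{proof}
Products of four $r_{ij}$ vanish on $C^{\otimes3}$. Write $\log(\rho_{12}\rho_{13}\rho_{23})=H_1+H_2+H_3$, where $H_k$ is the term of degree $k$ of the Campbell-Hausdorff series. The reversed product has logarithm $H_1-H_2+H_3$, and $H_2=0$ by \eqref{eq: CYBE}.
\end{proof}

\begin{proposition}\label{prop: nil Yangian}
There is a dual Yangian $F$ of $D$ with a coalgebra morphism $\iota:C\to F$ such that $\overline{\iota c}=c$ and $R(\iota c,\iota c')=\rho(c,c')$.
\end{proposition}
\begin{proof}
Let $C_+=C\cap\ker\ep$. Let $B=\bigl(\prod_kC_+^{\otimes k}\bigr)[[\hbar]]$ be the completed tensor algebra, and $\iota:C\to B$ the inclusion with $\iota1=1$. The coproduct, $T$ and the map $C\to\cO$ extend to $B$. Extend $\rho$ to a form $R$ by (Y2). On $C^{\otimes m}\otimes C^{\otimes n}$, it is the product of the forms $\rho_{i,m+j}(z)$, with $i$ increasing and $j$ decreasing. On $C_+^{\otimes m}\otimes C_+^{\otimes n}$ it is divisible by $\hbar^{\max(m,n)}$, so $R$ is continuous. The product formula gives (Y3)-(Y5), and repeated use of Lemma \ref{lem: exp} gives \eqref{eq: QYBE}. We impose two families of relations.

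\textit{Exchange relations.} Set $e(x)=m_z(x\ract R)-m_z^{\op}(R\lact x)$ for $x\in B\otimes B$. Then
$$
\Delta e(x)=e(x_{(1)})\otimes m_z(x_{(2)})+m_z^{\op}(x_{(1)})\otimes e(x_{(2)}).
$$
So the coefficients of the $e(x)$ generate a closed $T$-stable biideal $\mathcal K$. By \eqref{eq: QYBE} and (Y2), $R$ vanishes on $\mathcal K\otimes B$. Then so does $R^{-1}$, and by (Y4) $R$ vanishes on $B\otimes\mathcal K$. Hence $B/\mathcal K$ satisfies (Y1)-(Y5).

\textit{Jordan relations.} Define $s_\pm:C\otimes C\to B/\mathcal K$ by $s_\pm(c\otimes c')=\frac12(\iota c\,\iota c'\pm\iota c'\,\iota c)$. Then
$$
\Delta s_+(x)=s_+(x_{(1)})\otimes s_+(x_{(2)})+s_-(x_{(1)})\otimes s_-(x_{(2)}).
$$
If $x$ has weight at most $1$, then $x\ract\rho=x=\rho\lact x$, and so $s_-(x)=0$ by (Y1). Consequently $s_+$ is a coalgebra morphism on $(\cO\otimes\cO)_{\le2}$. So is $\iota\mu$, where $\mu$ is the product of $\cO$. For $x\in(\cO\otimes\cO)_{\le2}$ and $c\in C$, we have
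$$
R(s_+(x),\iota c)=\tfrac12(\rho_{13}\rho_{23}+\rho_{23}\rho_{13})(x\otimes c)
=e^{\hbar(r_{13}+r_{23})}(x\otimes c)=R(\iota\mu(x),\iota c),
$$
where all arguments are $z$. The middle equality holds because the two sides agree to second order, and higher terms vanish by \eqref{eq: weight}. As both maps are coalgebra morphisms, (Y2) shows that $R(s_+(x)-\iota\mu(x),\,\cdot\,)=0$. The elements $s_+(x)-\iota\mu(x)$ generate a closed $T$-stable biideal. Let $F$ be the quotient. As before, $R$ descends to $F$. So does the map to $\cO$.

It remains to check (Y0). Choose a basis $(a_i)$ of $D$ adapted to $I\subset I^\perp$. By the Jordan relations, $\iota$ takes a monomial of length $l$ lying in $C$ to an iterated symmetrized product of $l$ elements $\iota a_i$. Therefore $F$ is adic, and $\hbar$ and the $\iota a_i$ span $F^1/F^2$. Their commutators lie in $\hbar\fr i$ by (Y1). Finally let $f$ be a torsion element, so that $R(f,\,\cdot\,)=0$. For $b_1,\dots,b_k\in D$, (Y2) and (Y5) give
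$$
R(f,\iota b_1\cdots\iota b_k)\equiv\hbar^k\bar f(x_k\cdots x_1)\mod\hbar^{k+1},\qquad x_j=b_j\otimes(z+t)^{-1}.
$$
Set $z=1$. The elements $b\otimes(1+t)^{-1}$, $b\in D$, are dense in $\fr d$, since $T^nb$ gives $n!\,b\otimes(1+t)^{-n-1}$. Hence $\bar f=0$, and Lemma \ref{lem: flatness} applies.
\end{proof}

\subsection{General Cases}
Let $\sY=\sY(\fr s)$, and let $\sY^\circ$ be the algebra spanned by the homogeneous $\C[\hbar]$-linear maps $\sY\to\C[\hbar]$. Then $\sY^\circ/\hbar\sY^\circ$ is the graded dual of $U(\fr s[t])$. This is a polynomial ring over $U(\fr s)^*$. It is contained in $\cO(\Cur\fr s)$, and its cotangent space is $\Cur\fr s$. Set $F(\fr s)=\varprojlim\sY^\circ/\fr i^k$.

Since $\sY$ is conilpotent, evaluation at each $y\in\sY$ extends continuously to $F(\fr s)$. A torsion element $f$ vanishes at all $y$, and so $\bar f=0$. Lemma \ref{lem: flatness} gives (Y0), and it follows that $\sY$ separates the points of $F(\fr s)$. By the monomial bases, $F(\fr s\oplus\fr s)=F(\fr s)\otimes F(\fr s)$. The transposes of the product of $\sY$ and of $\partial$ thus define $\Delta$ and $T$. The form $R(f,g)=(f\otimes g)(\sR)$ is divisible by $\hbar^k$ if $f$ or $g$ lies in $\fr i^k$, by (D2). So it extends to $F(\fr s)$. The axioms (Y1)-(Y5) are the transposes of the identities in (D2).

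The tensor product of dual Yangians is a dual Yangian of the orthogonal sum. With Propositions \ref{prop: decomposition} and \ref{prop: nil Yangian}, we obtain the following.

\begin{theorem}\label{thm: Yangian}
Every quadratic Lie conformal algebra $D=\Cur\fr s\oplus D'$ has a dual Yangian, namely $F=F(\fr s)\otimes F'$, where $F'$ is given by Proposition \ref{prop: nil Yangian} for $D'$.
\end{theorem}

From now on $F$ denotes this dual Yangian.

\section{Quantization of Lagrangian Subalgebras}
\subsection{Parabolic Reduction}
Let $\fr s=\fr n^-\oplus\fr m\oplus\fr a\oplus\fr n$ be the decomposition attached to a parabolic subalgebra. Choose simple roots for which it is standard, and let $\Sigma$ index those of $\fr m$. Define a second grading on $\sY$, the \textit{height}, by giving $x_{i,k}^\pm$ height $\pm1$ for $i\notin\Sigma$ and the other generators height $0$. Let $\sY^{>0}$ be the part of positive height, and $N=\sY/\sY\sY^{>0}$.

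Lift bases of $\fr n^-[t]$, $(\fr m\oplus\fr a)[t]$ and $\fr n[t]$, in this order, to bihomogeneous elements. The ordered monomials form a basis of $\sY$. Let $E$ be the span of those with a factor from $\fr n[t]$. Then $\sY^{>0}\subset E\subset\sY\sY^{>0}$. The ideal $\sY\sY^{>0}$ is spanned by products $bb'e$, where $b,b'$ are monomials with no such factor and $e$ is a nonempty monomial in $\fr n[t]$. Reordering $bb'$ modulo $\hbar$ gives $\sY\sY^{>0}\subset E+\hbar\sY\sY^{>0}$, and hence $\sY\sY^{>0}=E$.

It follows that the part $\bar\sY$ of $N$ of height zero is an algebra which deforms $U((\fr m\oplus\fr a)[t])$, and that $N$ is a free right $\bar\sY$-module on the monomials in $\fr n^-[t]$. Acting on $1^{\otimes k}\in N^{\otimes k}$ gives an algebra morphism from the part of $\sY^{\otimes k}$ of height zero to $\bar\sY^{\otimes k}$. In this way $\bar\sY$ inherits $\Delta$, $\partial$ and a series $\bar\sR$ satisfying the identities of (D2).

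\begin{lemma}\label{lem: Levi}
Let $Z=S(\fr a[t])[\hbar]$. There is an isomorphism of graded algebras $\bar\sY\cong\sY(\fr m)\otimes Z$, equal to the identity modulo $\hbar$, under which $\bar\sR=\sR_{\fr m}\exp(\hbar r_{\fr a})$.
\end{lemma}
\begin{proof}
By (D3) there is a morphism $\sY(\fr m)\to\bar\sY$ commuting with $\partial$. It respects $\Delta$ by \eqref{eq: coproduct t}, because the terms with $x_\beta^+\in\fr n$ kill $1\otimes1$. The matrix $(b_{jk}(x))_{j,k\in\Sigma}$ has an inverse $(b^{jk}(x))$ over $\C[[x]]$. For $i\notin\Sigma$, set
$$
\zeta_i(v)=\theta_i(v)-\sum_{j,k\in\Sigma}b_{ij}(\hbar v)b^{jk}(\hbar v)\theta_k(v).
$$
Its coefficients commute with each other and, by \eqref{eq: theta}, with $\sY(\fr m)$. They reduce to a basis of $\fr a[t]$, and $\partial\zeta_i(v)=v\zeta_i(v)$. This gives a $\partial$-equivariant isomorphism $\bar\sY\cong\sY(\fr m)\otimes Z$, which we will modify on $Z$.

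We claim that the commutant of $\Delta_z\sY(\fr m)$ in $\bar\sY^{\otimes2}((z^{-1}))$ is $Z^{\otimes2}((z^{-1}))$. After subtracting the component in $Z^{\otimes2}$ and dividing by a power of $\hbar$, it suffices to prove this modulo $\hbar$. Let $x\in\fr m$ and $n>k$. Then
\begin{align*}
\Delta_z\bigl(x\,(t/z)^n(t-z)^k\bigr)&=xt^k\otimes1+O(z^{-1}),\\
\Delta_z\bigl(x\,(1-t/z)^nt^k\bigr)&=1\otimes xt^k+O(z^{-1}).
\end{align*}
So the leading coefficient of an element of the commutant commutes with both copies of $\fr m[t]$. It lies in $S(\fr a[t])^{\otimes2}$, since $U(\fr m[t])$ has trivial center \cite[Proposition 2.12]{MNO96}. Subtracting it and repeating proves the claim.

The claim shows that $Z$ is a subbialgebra, which is cocommutative by the first identity of (D2). It is conilpotent, so the convolution logarithm of $\mathrm{id}_Z$ is defined. This operator takes values in the primitive elements, commutes with $\partial$, and fixes $\fr a[t]$ modulo $\hbar$. Applying it to the generators, we may assume that $\fr a[t]$ is primitive.

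The claim also shows that $\sR_{\fr m}^{-1}\bar\sR$ has coefficients in $Z\otimes Z$. By the two coproduct identities in (D2), its logarithm is primitive in each factor. By homogeneity and translation covariance, the logarithm is $\hbar(P(\hbar\partial_z)\otimes1)r_{\fr a}(z)$ for some $P\in\operatorname{End}(\fr a)[[x]]$ with $P(0)=1$. Unitarity gives $P(-x)^\top=P(x)$. The same identity holds for $P^{1/2}$. So the automorphism $\nu=P^{1/2}(\hbar\partial)$ of $\fr a[t][\hbar]$ satisfies $(\nu\otimes\nu)r_{\fr a}=(P(\hbar\partial_z)\otimes1)r_{\fr a}$. Changing the generators of $Z$ by $\nu$ completes the proof.
\end{proof}

\begin{lemma}\label{lem: module}
Suppose that $\fr m=\fr k\oplus\bar{\fr k}$, with diagonal $\fr q$. There is a graded $(\sY,Z)$-bimodule $M$, free over $Z$, with a vector $u$ of degree zero, such that
$$
M/\hbar M=U(\fr s[t])/U(\fr s[t])(\fr n\oplus\fr q)[t],\qquad
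\sR\,(u\otimes u)=(u\otimes u)\exp(\hbar r_{\fr a}).
$$
Modulo $\hbar$, the vector $u$ is $1$ and $Z$ acts by right multiplication.
\end{lemma}
\begin{proof}
By (D1) and the uniqueness in (D2), $\sY(\bar{\fr k})=\sY(\fr k)$ as algebras and $\sR_{\bar{\fr k}}=\sR_{\fr k}^{-1}$. Let $\sY(\fr m)$ act on $X=\sY(\fr k)$ by $(y\otimes y')x=yx\,\mathsf S(y')$, where $\mathsf S$ is the antipode. The coproduct identities imply $(\mathsf S\otimes\mathsf S)\sR_{\fr k}=\sR_{\fr k}$. Hence $\sR_{\fr m}$ sends $1\otimes1\in X\otimes X$ to $\sR_{\fr k}\sR_{\fr k}^{-1}=1\otimes1$. By Lemma \ref{lem: Levi}, $M=N\otimes_{\sY(\fr m)}X$ and $u=1\otimes1$ have the required properties.
\end{proof}

\subsection{Isotropic Coideal Subalgebras}
We call a subspace $\mathcal S\subset F$ \textit{isotropic} if $R\lact(f\otimes g)=f\otimes g$ for all $f,g\in\mathcal S$.

\begin{proposition}\label{prop: isotropic}
For every Lagrangian subalgebra $L\subset D$, there is an isotropic subspace $\mathcal S\subset\ker\ep$ with $d\mathcal S=L$.
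\end{proposition}
\begin{proof}
We use the notation of Proposition \ref{prop: Lagrangian}. Choose a $\C$-linear complement of $L'$ in $D''$ such that the decomposition is compatible with the flag $I\subset I^\perp$. Dually, $\fr d''=\fr c\oplus\fr l'$ as filtered spaces. The map $(y,x)\mapsto\log(e^ye^x)$ is a formal automorphism of $\fr c\oplus\fr l'$ with linear term the identity. Its pull-back does not increase weights, and neither does the inverse. So for $a\in L'$, the function
$$
c_a(e^ye^x)=a(y)
$$
lies in $\cO(D'')_{\le2}$, and $dc_a=a$. Let $\mathcal C$ be the span of $1$ and the $c_a$. Its elements are invariant under right translations by $\exp\fr l'$, that is, $(1\otimes d)\Delta c\in\cO(D'')\otimes L'$. The $r$-matrix $r_{\fr a}+r'$ of $D''$ vanishes on $L'\otimes L'$. Hence
\begin{equation}\label{eq: C isotropic}
e^{\hbar r_{\fr a}}e^{\hbar r'}\lact(c\otimes c')=c\otimes c',\qquad c,c'\in\mathcal C.
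\end{equation}
Since $\Cur\fr a$ has weight $1$, we have $\mathcal C\subset S^{\le2}(\Cur\fr a)\otimes\cO(D')_{\le2}$.

Take $M$ and $u$ from Lemma \ref{lem: module}. For a homogeneous $Z$-linear map $\xi:M\to Z$ and $p\in S^{\le2}(\Cur\fr a)$, define $\xi^*p\in\sY^\circ$ by $(\xi^*p)(y)=p(\xi(yu))$. Evaluating on $\sY\otimes\sY$, we find
$$
R\lact(\xi^*p\otimes\eta^*p')=(\xi^*\otimes\eta^*)\bigl(e^{\hbar r_{\fr a}}\lact(p\otimes p')\bigr).
$$
By Proposition \ref{prop: nil Yangian}, the map $\iota\otimes\iota$ likewise intertwines the actions of $e^{\hbar r'}$ and of the $R$-matrix of $F'$. So by \eqref{eq: C isotropic}, the elements $(\xi^*\otimes\iota)c\in F$, for all $\xi$ and all $c\in\mathcal C$, span an isotropic subspace. Subtracting their counits preserves isotropy.

Choose a homogeneous $Z$-basis of $M$ which contains $u$ and lifts the ordered monomials in $(\fr n^-\oplus\fr k)[t]$. If $\xi$ is the coefficient of $u$, then $(\xi^*\otimes\iota)c_a$ has differential $a$. If $\xi$ runs over the coefficients of the monomials of length one, the differentials of $\xi^*1$ span the annihilator of $(\fr n\oplus\fr q\oplus\fr a)[t]$ in $\Cur\fr s$, which is $\Cur(\fr n\oplus\fr q)$. These two families give $\mathcal S$.
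\end{proof}

\begin{theorem}\label{thm: coideal}
For every Lagrangian subalgebra $L\subset D$, there is a closed $T$-stable subalgebra $A\subset F$ with the following properties.
\begin{enumerate}[$(1)$]
\item $A$ has a topological basis of ordered monomials in elements whose differentials form a basis of $L$. Moreover $\fr l\lact\bar f=0$ for $f\in A$.
\item $\Delta A\subset F\otimes A$.
\item $R(f,g)=\ep(f)\ep(g)$ for $f,g\in A$.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $\mathcal S$ as above and set
$$
A=\{f\in F\mid R\lact(f\otimes s)=f\otimes s\ \text{for all}\ s\in\mathcal S\}.
$$
By (Y2) and (Y3), this is a closed $T$-stable subalgebra. It contains $\mathcal S$, and $\hbar f\in A$ implies $f\in A$. Choose $f_i\in\mathcal S$ whose differentials are a basis of $L$, and extend them by elements $g_j\in\ker\ep$ to a family giving a topological basis of $F$. Let $A_0\subset A$ be the closed span of the ordered monomials in the $f_i$.

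For $f\in A$, apply $1\otimes\ep$ to the term of order $\hbar$ of the defining equation. By \eqref{eq: r} we get $(ds\otimes(z+t)^{-1})\lact\bar f=0$, so that $\fr l\lact\bar f=0$. Subtracting an element of $A_0$, we may assume that every monomial of $f$ contains some $g_j$. The term of lowest order of $\bar f$ is then a polynomial on $\fr d$ which is invariant under translations by $\fr l$. It lies both in $S(L)$ and in the ideal generated by the $dg_j$. Hence $\bar f=0$. Thus $A=A_0+\hbar A$, so $A=A_0$ and (1) holds.

For $f\in A$, expand $\Delta f$ in the monomial basis of the first factor. By coassociativity the coefficients satisfy the equations defining $A$, which gives (2). The elements $g$ with $R\lact(f\otimes g)=f\otimes g$ for all $f\in A$ form a closed subalgebra containing $\mathcal S$. It contains $A$ by (1), and applying $\ep\otimes\ep$ gives (3).
\end{proof}

\section{Quantization of Lie Conformal Bialgebras}
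\subsection{The Twisted Product}
Let $(L,\delta)$ be a finite Lie conformal bialgebra with double $D=L_+\oplus L_-$. Let $A_\pm\subset F$ be attached to $L_\pm$ by Theorem \ref{thm: coideal}. By the monomial bases, the product $A_+\otimes A_-\to F$ is an isomorphism. Define a form $J=J(z)$ on $F\otimes F$ by
$$
J(a_+a_-,b_+b_-)=\ep(a_+)\,R^{-1}(a_-,b_+)\,\ep(b_-),\qquad a_\pm,b_\pm\in A_\pm,
$$
and set
\begin{equation}\label{eq: Y}
Y(f,z)g=m_z\bigl(J\lact(f\otimes g)\ract J^{-1}\bigr).
\end{equation}

\begin{proposition}\label{prop: vertex bialgebra}
With $Y$, the vacuum $1$, the operator $T$ and its original coalgebra structure, $F$ is a complete vertex bialgebra.
\end{proposition}
\begin{proof}
The form $J$ satisfies (Y3) and $J(1,f)=J(f,1)=\ep(f)$. This gives the vacuum and translation axioms. Since $m_z$ is a coalgebra morphism and $JJ^{-1}=1$, both $\Delta$ and $\ep$ respect $Y$. It remains to check the hypothesis of Lemma \ref{lem: complete VA}.

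Let $x=f\otimes g\otimes h$ and $m_{z,w}(x)=(e^{zT}f)(e^{wT}g)h$. From \eqref{eq: Y},
\begin{equation}\label{eq: YY}
Y(f,z)Y(g,w)h=m_{z,w}(K\lact x\ract K^{-1}),\qquad K=\bigl(J(z)\circ(1\otimes m_w)\bigr)J_{23}(w).
\end{equation}
By (Y1), $m_w(R^{-1}\lact y)=m_w^{\op}(y\ract R^{-1})$ for $y\in F\otimes F$. With $\Delta A_\pm\subset F\otimes A_\pm$, this gives
$$
m_w\bigl(J(w)\lact(b_+b_-\otimes c_+c_-)\bigr)
=R(w)^{-1}(b_{-(1)},c_{+(1)})\,\bigl((e^{wT}b_+)c_{+(2)}\bigr)\bigl((e^{wT}b_{-(2)})c_-\bigr).
$$
The last two factors lie in $A_+$ and $A_-$, so we can evaluate $J(z)$ on them.

To state the result, label the factors of $F^{\otimes6}$ by $1^+,1^-,2^+,2^-,3^+,3^-$. For a form $\phi$ on $F^{\otimes3}$, let $\phi^\natural$ be its pull-back by the map multiplying the factors $i^+$ and $i^-$. The operation $\natural$ respects convolution. Write $\psi\sim\psi'$ if two forms agree on $(A_+\otimes A_-)^{\otimes3}$. This subspace is a left coideal, so $\psi\sim\psi'$ implies $\chi\psi\sim\chi\psi'$. Let $R_{i^\pm j^\pm}$ have the argument $z_i-z_j$, where $(z_1,z_2,z_3)=(z,w,0)$. Then (Y2) and (Y3) yield
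\begin{equation}\label{eq: K}
K^\natural\sim R_{2^-3^+}^{-1}R_{1^-2^+}^{-1}R_{1^-3^+}^{-1}.
\end{equation}
In particular, $K$ is the expansion for $|z|>|w|$ of a form with values in $\C[z^{-1},w^{-1},(z-w)^{-1}][[\hbar]]$, which we also call $K$.

Let $K'$ be obtained from $K$ by exchanging the first two factors and the variables $z,w$. By (Y2), $R_{12}^\natural=R_{1^+2^-}R_{1^+2^+}R_{1^-2^-}R_{1^-2^+}$. Forms on disjoint sets of factors commute, and so
\begin{align*}
(R_{12}K)^\natural&\sim R_{1^+2^-}R_{1^+2^+}R_{1^-2^-}R_{2^-3^+}^{-1}R_{1^-3^+}^{-1}\\
&=R_{1^+2^-}R_{1^-3^+}^{-1}R_{2^-3^+}^{-1}R_{1^-2^-}R_{1^+2^+}\\
&\sim R_{1^-3^+}^{-1}R_{2^-1^+}^{-1}R_{2^-3^+}^{-1}\sim K'^\natural.
\end{align*}
The second line uses \eqref{eq: QYBE}, and the third uses Theorem \ref{thm: coideal}(3) and (Y4). Thus $K'=R_{12}K$. Set $x'=K\lact x\ract K^{-1}$. By \eqref{eq: YY}, the two products $Y(f,z)Y(g,w)h$ and $Y(g,w)Y(f,z)h$ are expansions of
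$$
m_{z,w}(x')\qquad\text{and}\qquad m_{z,w}^{\op}(R_{12}\lact x'\ract R_{12}^{-1}),
$$
where $m_{z,w}^{\op}$ multiplies the first two factors in the opposite order. These are equal by (Y1) with the variable $z-w$, translated by $e^{wT}$.
\end{proof}

\begin{proposition}\label{prop: V}
There is a complete vertex bialgebra $V$, isomorphic to $\cO(L)[[\hbar]]$ as a topological module, such that $V/\hbar V$ is the commutative vertex bialgebra $\cO(L)$ of functions on $\exp\fr l_+$, and
\begin{equation}\label{eq: linear part}
d\bigl(\hbar^{-1}f_{(n)}g\bigr)=(df)_{(n)}(dg)\qquad\text{for } f,g\in V,\ n\ge0.
\end{equation}
\end{proposition}
\begin{proof}
Let $\mathcal N\subset F$ be the image of $(A_+\cap\ker\ep)\otimes A_-$. It is the closed right ideal generated by $A_+\cap\ker\ep$ for the associative product. It is $T$-stable, and it is a coideal by Theorem \ref{thm: coideal}(2). The form $J$ vanishes on the coideal $\mathcal N\otimes F$, and hence so does $J^{-1}$. Their actions therefore preserve $\mathcal N\otimes F$, and $Y(\mathcal N,z)F\subset\mathcal N((z))$. By skew-symmetry, $\mathcal N$ is an ideal of the vertex algebra. So $V=F/\mathcal N\cong A_-$ is a complete vertex bialgebra. By Theorem \ref{thm: coideal}(1), restriction to $\exp\fr l_+$ identifies $V/\hbar V$ with $\cO(L)$.

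Write $J\equiv1+\hbar j\bmod\hbar^2$. The form $j$ depends only on differentials, and $j(a,b)=-r(a_-,b_+)$, where $a_\pm,b_\pm$ are the components in $L_\pm$. Let $f,g\in A_-$, $a=df$, $b=dg$ and $x\in\fr l_+$. By \eqref{eq: Y}, the series $\sum_{n\ge0}d(\hbar^{-1}f_{(n)}g)(x)z^{-n-1}$ is the singular part of
$$
(a\otimes b)\bigl([e^{z\partial}x\otimes1+1\otimes x,\ j]\bigr).
$$
We have $j(\,\cdot\,,b)=0$ and $j(a,\,\cdot\,)=-a\otimes(z-t)^{-1}$. By invariance, the expression equals
$$
-\bigl([a\otimes(z-t)^{-1},\,b\otimes t^{-1}],\,x\bigr)=-\sum_{n\ge0}(a_{(n)}b)(x)\,z^{-n-1}.
$$
Replacing $\hbar$ by $-\hbar$ gives \eqref{eq: linear part}.
\end{proof}

\subsection{Proof of the Main Theorem}
Let $\fr v=\ker\ep\subset V$, an ideal. Choose $f_i\in\fr v$ whose differentials are an ordered $\C$-basis of $L$. By monomials we now mean the elements $f_{i_1(-1)}\cdots f_{i_l(-1)}1$ with $i_1\le\dots\le i_l$. Let $V^k$ be the closed span of the elements
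$$
\hbar^jg^1_{(n_1)}\cdots g^l_{(n_l)}1,\qquad g^1,\dots,g^l\in\fr v,\quad n_1,\dots,n_l\in\mathbb Z,\quad j+l\ge k.
$$
The Borcherds identity gives $V^k{}_{(n)}V^l\subset V^{k+l}$ for all $n$.

\begin{lemma}\label{lem: filtration}
The monomials are a topological basis of $V$. The space $V^k$ is the closed span $P^k$ of the products of $\hbar^j$ and monomials of length $l$ with $j+l\ge k$.
\end{lemma}
\begin{proof}
In the quotient of $V$ by an open ideal, $\hbar$ is nilpotent, and all sufficiently long products of modes of $\fr v$ have image divisible by $\hbar$. So $V^k$ tends to zero. The monomials reduce to a topological basis of $\cO(L)$, which gives the first assertion. In particular $P^k\subset V^k$ is open.

The vertex algebra $\bigoplus_kV^k/(V^{k+1}+\hbar V^{k-1})$ is generated by its part of degree one, which is $T$-stable and spanned by the $f_i$. It is commutative, since $\fr v_{(n)}\fr v\subset\fr v\cap\hbar V=\hbar\fr v$ for $n\ge0$. So $V^k\subset P^k+V^{k+1}+\hbar V^{k-1}$. By induction on $k$, we get $V^k\subset P^k+V^{k+1}$. Iterating gives $V^k=P^k$.
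\end{proof}

\begin{theorem}\label{thm: main}
Every finite Lie conformal bialgebra has a quantization.
\end{theorem}
\begin{proof}
Let $\mathcal V$ be the $\hbar$-adic completion of $\sum_k\hbar^{-k}V^k\subset V[\hbar^{-1}]$. By Lemma \ref{lem: filtration}, it is topologically free on the monomials in $\hat f_i=\hbar^{-1}f_i$. All products extend to $\mathcal V$. Since the $V^k$ are open, each $Y(f,z)g$ has a pole of finite order modulo $\hbar^N\mathcal V$. The Borcherds identity is inherited from $V$. Hence $\mathcal V/\hbar^N\mathcal V$ is a vertex algebra. From $\Delta\fr v\subset\fr v\otimes V+V\otimes\fr v$ we get $\Delta V^k\subset\sum_iV^i\otimes V^{k-i}$. Also $\ep(V^k)\subset\hbar^k\C[[\hbar]]$. So $\Delta$ and $\ep$ extend to $\mathcal V$.

For $a\in L$, choose $f\in\fr v$ with $df=a$, and set $\hat a=\hbar^{-1}f$. Two choices of $f$ differ by an element of $V^2$, so $\hat a$ is well defined modulo $\hbar\mathcal V$. By \eqref{eq: linear part}, $a\mapsto\hat a$ is a morphism of Lie conformal algebras $L\to\mathcal V/\hbar\mathcal V$. The induced map $V(L)\to\mathcal V/\hbar\mathcal V$ takes the Poincar\'e-Birkhoff-Witt basis to the monomial basis, and is an isomorphism.

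Finally, $\Delta f=f\otimes1+1\otimes f+\omega$ with $\omega\in\fr v\otimes\fr v$. So $\hat a$ is primitive modulo $\hbar$. The tensor $(d\otimes d)(\omega-\omega_{21})$ takes the value $a([x,y])$ on $x,y\in\fr l_+$, and thus equals $\delta(a)$ by Theorem \ref{thm: double}. This says that $(\Delta-\Delta^{\op})\hat a\equiv\hbar\,\delta(a)\bmod\hbar^2$.
\end{proof}

\subsection{Coisson-Lie Group Cases}
Let $L$ be a finite $\C[T]$-module with a Lie cobracket commuting with $T$. A \textit{formal coisson-Lie group of finite type} is a Hopf algebra $\cO(L)$ with a continuous structure of Poisson vertex algebra for which $\Delta$ and $\ep$ are morphisms.

\begin{corollary}\label{cor: groups}
For every formal coisson-Lie group $\cO(L)$ of finite type, there is a complete vertex bialgebra $V\cong\cO(L)[[\hbar]]$ which deforms $\cO(L)$, and in which $\hbar^{-1}[f_\lambda g]$ reduces modulo $\hbar$ to the given bracket.
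\end{corollary}
\begin{proof}
The linear part of the bracket makes $L$ a Lie conformal algebra. The skew-symmetric quadratic term of the compatibility with $\Delta$ is the cocycle condition for $\delta$. So Proposition \ref{prop: V} applies. The bracket induced by $V$ is compatible with $\Delta$ and has the same linear part as the given one. Suppose that the two differ, and let $k\ge2$ be the lowest order occurring in their difference on $L\otimes L$. The terms of order $k$ in the compatibility with $\Delta$ say that this part of the difference is primitive in $S(L)$. But $S^k(L)$ contains no nonzero primitive element.
\end{proof}

\begin{example}
Let $L=\C[T]v\oplus\C[T]a$, with
\begin{gather*}
[v_\lambda v]=(T+2\lambda)v,\qquad[v_\lambda a]=Ta,\qquad[a_\lambda a]=0,\\
\delta(v)=T(a\wedge v),\qquad\delta(a)=a\wedge Ta.
\end{gather*}
Here $\delta$ is the coboundary of $v\wedge a$, and its transpose is the bracket of the semidirect product of formal vector fields and one-forms. Both $L$ and its dual contain $\Vir$. The group quantized by Corollary \ref{cor: groups} is thus the group of formal diffeomorphisms extended by one-forms, which is not the jet group of a finite-dimensional group.
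\end{example}

\begin{example}
Let $G$ be a Poisson-Lie group with complexified Lie bialgebra $\fr g$, and let $G^*$ be its dual group. The part of degree zero of Okumura's complex for the cotangent Lie algebroid of $G^*$ is the algebra $C^{\infty,\gamma c}_{\mathrm{ch},G^*}$ of functions on jets \cite[Section 6.2]{Oku13}. Its completion at the identity is $\cO(\Cur\fr g)$, with the bracket $\{f_\lambda g\}=\{f,g\}$ for functions $f,g$ on $G^*$. Corollary \ref{cor: groups} deforms this commutative vertex algebra along the Poisson bracket, compatibly with the group law.
\end{example}

\end{document}
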